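\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\hf}{\hat f}
\newcommand{\hp}{\hat\varphi}
\newcommand{\vp}{\varphi}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CR}{\mathcal R}
\newcommand{\tC}{\tilde C}
\newcommand{\hel}{\big(\hat f^{1/2}-f_0^{1/2}\big)^2}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Adaptation of the log-concave MLE]{Adaptation of the log-concave maximum likelihood estimator to smooth densities in dimensions four and higher}
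\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The log-concave maximum likelihood estimator (MLE) estimates a density on $\mathbb R^d$ from $n$ observations without tuning parameters. For $d\ge2$, its worst-case squared Hellinger risk is $n^{-2/(d+1)}$, up to a logarithm. At Gaussian densities it is known to attain the rate $n^{-4/(d+4)}$, up to logarithms, when $d\le3$. For $d\ge4$ the entropy integral diverges, and it has been an open problem whether the MLE adapts to such densities. We prove that it does. The main result is the risk bound $C(n^{-4/(d+4)}+n^{-8/(3d)})$, valid for every $d\ge4$ at smooth, strongly log-concave densities, including all Gaussians. Thus the worst-case rate is improved by a power of $n$ in every dimension $d\ge4$, and the rate $n^{-4/(d+4)}$ is attained, without logarithms, for $4\le d\le8$. We also show that the expected normalized log-likelihood ratio is at least $cn^{-2/d}$, so for $d\ge5$ the result cannot be obtained by bounding this ratio. Instead, we compare the MLEs of samples that are moved by flows preserving the true distribution.
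\end{abstract}

\maketitle

\section{Introduction}

\subsection{The log-concave maximum likelihood estimator (MLE)}
Let $X_1,\dots,X_n$ be independent random vectors in $\R^d$ with a log-concave density $f_0$. The MLE, denoted $\hf$, maximizes $\sum_i\log f(X_i)$ over all upper semicontinuous log-concave densities $f$ \cite{CSS}. Its error is usually measured by the squared Hellinger distance or by the normalized log-likelihood ratio,
\begin{equation}\label{losses}
d_H^2:=\int_{\R^d}\hel dx,\qquad d_X^2:=\frac1n\sum_{i=1}^n\log\frac{\hf(X_i)}{f_0(X_i)}.
\end{equation}
One always has $d_H^2\le d_X^2$, see \cite{FGKS}.

Convexity resembles a bound on two derivatives, for which the benchmark rate in squared loss is $n^{-4/(d+4)}$. On the basis of the entropy of convex functions \cite{Bron} and the theory of minimum contrast estimators \cite{BM}, Seregin and Wellner \cite[Section 2.6]{SW} conjectured that the MLE attains this rate in Hellinger distance if $d\le3$, and fails to attain it if $d\ge4$.

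The worst case turned out to be governed by a different effect, namely the estimation of the support. Kim and Samworth \cite{KS} proved that the minimax risk is at least $cn^{-2/(d+1)}$ for $d\ge2$. The MLE attains this bound up to a logarithm. This is shown in \cite{KS} for $d=2,3$, and by Kur, Dagan and Rakhlin \cite{KDR} for $d\ge4$, following earlier work \cite{SD,CDSS}.

These results leave open the question for smooth densities, such as the Gaussian. For $d\le2$ the benchmark coincides with the worst-case rate. For $d=3$, Feng, Guntuboyina, Kim and Samworth \cite{FGKS} proved that $\E d_X^2$ is at most $n^{-4/7}$, up to logarithms, over a class that contains the Gaussians. They point out that their method stops at $d=3$ because of the divergence of the entropy integral, and that it is unclear whether the method of \cite{CDSS,KDR} gives any adaptation. We are not aware of an earlier bound on the Hellinger risk of the MLE at a Gaussian density, in any dimension $d\ge4$, that improves the worst-case exponent.

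Two results on least squares regression are closely related. Kur, Putterman and Rakhlin \cite{KPR} showed that, over a convex class, the variance of the estimator is bounded by the minimax rate, so that any suboptimality is due to bias. The recent preprint \cite{CLS} shows that convex least squares on a cube has risk $n^{-5/(2d)+o(1)}$ at a strongly convex function with Lipschitz Hessian, for $d\ge5$. In that problem the error near a face of the cube is already of the order of the whole risk when $d\ge6$, and the rate $n^{-4/(d+4)}$ is missed when $d\ge7$.

\subsection{New result: adaptation in every dimension $d\ge4$}
Suppose the Hessian of $\vp_0:=-\log f_0$ is bounded above and below by positive multiples of the identity, and $\vp_0$ has H\"older smoothness $\beta\in(2,4]$. Theorem~\ref{thm:main} states that
\begin{equation}\label{intro bound}
\E d_H^2\le C\big(n^{-4/(d+4)}+n^{-\gamma}\big),\qquad \gamma:=\frac{4\beta}{d(\beta+2)},
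\end{equation}
for all $d\ge4$. Since $\gamma>2/d$, this improves the worst-case rate by a power of $n$. If $\beta\ge d/2$, the first term dominates. In particular, at Gaussian densities the MLE attains the rate $n^{-4/(d+4)}$ for $4\le d\le8$, and the inefficiency conjectured in \cite{SW} does not occur there.

Theorem~\ref{thm:lower} gives the lower bounds $\E d_X^2\ge cn^{-2/d}$ and $\E d_H^2\ge cn^{-4/d}$. Hence, for $d\ge5$, the two losses in \eqref{losses} have different polynomial orders. We do not determine the exact exponent of the Hellinger risk. In particular, for $d\ge9$ we obtain only $n^{-8/(3d)}$ at a Gaussian, and whether $n^{-4/(d+4)}$ is attained remains open. Nor do we claim that \eqref{intro bound} is the minimax rate over a class of smoothness $\beta>2$.

The proof is local. Near a point $x$, the spacing between observations is $h\approx(nf_0(x))^{-1/d}$. Let $w=\log(f_0/\hf)$. We first show that $|w|\le Ch$. This alone would give the rate $n^{-2/d}$. The gain comes from three further estimates.
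\begin{enumerate}
\item Given the observations outside a small ball, $w$ is close in $L^2$ of that ball to a deterministic function. The distance is of order $(nf_0(x))^{-2/(d+4)}$.
\item The averages of $w$ at a scale $r\ge h^{1/2}$ are of order $h^2/r^2$.
\item The mean square oscillation of the deterministic function at the scale $r$ is of order $h^2r^{\beta-2}$, up to the error in (1).
\end{enumerate}
Balancing (2) and (3) gives the exponent $\gamma$.

Estimate (1) is a local version of the variance bound of \cite{KPR}. As in \cite{Chat,KPR}, it follows from strong convexity and concentration of the optimal value. The main step is (3). We move the observations forward and backward along a flow that preserves the true distribution. The two new samples have the same law as the original one. We pull their solutions back along the flow and average them. The first order violations of convexity cancel, and the average is nearly admissible and nearly optimal for the original sample. By strong convexity, the two pulled back solutions must be close to each other. Pairs of opposite deformations are used for a similar cancellation in Mermin--Wagner type arguments, see e.g.\ \cite{Rich}.

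\subsection{Organization of the paper}
Section~\ref{sec:notation} fixes notation and recalls standard inequalities. Section~\ref{sec:setting} contains the assumptions and the main results, Theorems~\ref{thm:main} and \ref{thm:lower}. In Section~\ref{sec:opt} we extend the optimality condition of the MLE to nonconvex test functions. In Section~\ref{sec:unif} we prove the bound $|w|\le Ch$. Estimates (1)--(3) are obtained in Section~\ref{sec:local}. They are summed in Section~\ref{sec:sum}, which finishes the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}. Three technical lemmas are proved in the appendices.

\section{Basic notation, convex functions, standard inequalities}\label{sec:notation}

For a signed measure $\mu$ we write $\mu(g)=\int g\,d\mu$. The closed ball with center $x$ and radius $r$ is $B(x,r)$. Dyadic cubes are half-open. If $Q$ is a cube or a ball, $2Q$ is its concentric double. The identity matrix is $I$.

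Inequalities for the Hessian $D^2g$ are understood in the sense of distributions. A continuous function on a convex body is convex if $D^2g\ge0$ in the interior. If $D^2g\ge-\Lambda I$ and $|g|\le S$ on $B(x,S^{1/2})$, and $g$ is differentiable at $x$, then
\begin{equation}\label{grad}
|\nabla g(x)|\le(2+\Lambda)S^{1/2}.
\end{equation}
This follows from $g(x+v)\ge g(x)+\nabla g(x)\cdot v-\Lambda|v|^2/2$.

We use Bronshtein's theorem \cite{Bron} in the following form. Let $Q$ be a cube or a ball, and consider the restrictions to $Q$ of the convex functions $2Q\to[-1,1]$. For $0<u\le1$, this class has a $u$-net in the uniform norm whose cardinality is at most
\begin{equation}\label{bron}
\exp(C_du^{-d/2}).
\end{equation}
We also use symmetrization and Dudley's entropy bound \cite{VW}, Bernstein's inequality, and the following two inequalities \cite{BLM}.
\begin{enumerate}
\item (McDiarmid) If a function $Z$ of $m$ independent variables changes by at most $b$ when one variable is changed, then $\PP(|Z-\E Z|>u)\le2\exp(-2u^2/(mb^2))$.
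\item (Talagrand) Let $Z=\sup_g|\sum_{i\le n}(g(X_i)-\E g(X_i))|$, where $g$ ranges over a class that is separable in the uniform norm, $|g|\le1$, and $n\E g^2(X_1)\le M$. Then $Z\le2\E Z+C\sqrt{M\tau}+C\tau$ with probability at least $1-e^{-\tau}$.
\end{enumerate}

The letters $c,C$ denote positive constants that depend only on $d$ and on the parameters $\beta,\Lambda$ introduced below. They may change from one occurrence to the next. The symbol $\tC$ stands for a quantity of the form $C(\log n)^C$. In all lemmas, $n$ is assumed to exceed a constant depending only on $d,\beta,\Lambda$.

\section{Setting, assumptions, and main results}\label{sec:setting}

\subsection{The density to be estimated}
Fix $d\ge4$, $\Lambda\ge1$ and $\beta\in(2,4]$, and put $\alpha=\beta-2$.

\begin{assumption}[Properties of $f_0=e^{-\vp_0}$]\label{ass}\leavevmode
\begin{enumerate}
\item $\vp_0\in C^2(\R^d)$, $\nabla\vp_0(0)=0$, and $I\le D^2\vp_0\le\Lambda I$.
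\item If $\alpha\le1$, then $|D^2\vp_0(x)-D^2\vp_0(y)|\le\Lambda|x-y|^\alpha$ for all $x,y$.
\item If $\alpha>1$, then $\vp_0\in C^3(\R^d)$, $|D^3\vp_0|\le\Lambda$, and $|D^3\vp_0(x)-D^3\vp_0(y)|\le\Lambda|x-y|^{\alpha-1}$ for all $x,y$.
\end{enumerate}
\end{assumption}

The MLE is affine equivariant, and the losses \eqref{losses} are affine invariant. Hence the theorems below also hold for all invertible affine images of such densities.

Let $P_0$ be the measure with density $f_0$, and let $A_t:=\{\vp_0\le t\}$. Assumption~\ref{ass} implies $|\vp_0(0)|\le C$ and, for $t\ge1$,
\begin{equation}\label{basic}
|\nabla\vp_0(x)|\le\Lambda|x|,\quad A_t\subset B(0,Ct^{1/2}),\quad P_0(\vp_0>t)\le Ct^{d/2}e^{-t}.
\end{equation}

\subsection{The estimator and its risk}
Let $P_n$ be the empirical measure and $\CC$ the convex hull of the sample, $n\ge d+1$. Almost surely $\CC$ has nonempty interior. In this case the MLE exists and is unique, and $\hf=e^{-\hp}$, where $\hp$ is convex, continuous and piecewise affine on $\CC$, and equals $+\infty$ outside $\CC$ \cite{CSS}. Let $\hat P$ be the measure with density $\hf$, and set
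\begin{equation}
w:=\hp-\vp_0,\qquad\nu:=P_n-P_0,\qquad\eta:=P_n-\hat P=\nu+(P_0-\hat P).
\end{equation}
Note that $D^2w\ge-\Lambda I$ in the interior of $\CC$. Optimizing over additive constants, we see that $w$ minimizes the convex functional
\begin{equation}\label{energy}
\CE(v):=P_n(v)+\int f_0e^{-v}dx
\end{equation}
over all $v$ such that $\vp_0+v:\R^d\to(-\infty,\infty]$ is convex. Differentiating at $t=0$ along $\hp+tg$ and along $(1+t)\hp$ gives the known optimality conditions (cf.\ \cite[Remark 2.3]{DSS})
\begin{equation}\label{kkt}
\eta(g)\ge0\ \text{ for all continuous convex $g$ on $\CC$},\qquad\eta(\hp)=0.
\end{equation}

The following theorem is the main result. Its proof occupies Sections~\ref{sec:opt}--\ref{sec:sum}.

\begin{theorem}\label{thm:main}
Let $d\ge4$, and let $f_0$ satisfy Assumption~\ref{ass}. There is $C=C(d,\beta,\Lambda)$ such that, for all $n\ge d+1$,
\begin{equation}\label{main}
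\E d_H^2\le C\big(n^{-4/(d+4)}+n^{-\gamma}\big),\qquad\gamma=\frac{4\beta}{d(\beta+2)}.
\end{equation}
In particular, $\E d_H^2\le Cn^{-4/(d+4)}$ if $\beta\ge d/2$.
\end{theorem}

The complementary lower bounds are proved in Section~\ref{sec:lower}.

\begin{theorem}\label{thm:lower}
Under the assumptions of Theorem~\ref{thm:main}, for all sufficiently large $n$,
\begin{equation}
\E d_X^2\ge cn^{-2/d},\qquad\E d_H^2\ge cn^{-4/d}.
\end{equation}
\end{theorem}

\subsection{Example}
The standard Gaussian density satisfies Assumption~\ref{ass} with $\beta=4$ and $\Lambda=1$. Thus \eqref{main} holds for all nondegenerate Gaussians, with $\gamma=8/(3d)$ and $C=C(d)$. The exponents $a$ in the resulting bounds $n^{-a}$ compare as follows.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|cccccc}
d&4&5&6&7&8&\ge9\\ \hline
\text{worst case \cite{KS,KDR}}&2/5&1/3&2/7&1/4&2/9&2/(d+1)\\
\text{Theorem~\ref{thm:main}}&1/2&4/9&2/5&4/11&1/3&8/(3d)
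\end{array}
\]

\section{The optimality condition for nonconvex test functions}\label{sec:opt}

\subsection{Fluctuations of the sample on cubes}
Define the local spacing
\begin{equation}\label{h}
h(x):=\lambda_n(nf_0(x))^{-1/d},\qquad
\lambda_n:=\begin{cases}(\log n)^{1/2},&d=4,\\1,&d\ge5.\end{cases}
\end{equation}
The next lemma is proved in Appendix~\ref{app:event}.

\begin{lemma}\label{lem:event}
There is a set $\Omega$ of samples, of probability at least $1-3n^{-2}$, on which $\CC$ has nonempty interior,
\begin{equation}\label{tails}
\max_i\vp_0(X_i)\le4\log n,\qquad P_n\big(\vp_0>\tfrac56\log n\big)\le n^{-4/5},
\end{equation}
and the following holds. For every dyadic cube $Q$ of side at most $1$ with $M_Q:=nP_0(Q)\ge n^{1/20}$, and every convex function $g$ on $2Q$,
\begin{equation}\label{noise0}
|\nu(g\one_Q)|\le C\lambda_n^2M_Q^{-2/d}P_0(Q)\sup_{2Q}|g|.
\end{equation}
\end{lemma}

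We mostly use \eqref{noise0} in the following form. Let $Q$ be a dyadic cube with center $z\in A_{(4/5)\log n}$ and side $s$, where $h(z)^{1/2}/4\le s\le(1+|z|)^{-1}$. Then, on $\Omega$,
\begin{equation}\label{noise}
|g|\le as^2,\ D^2g\ge-aI\text{ on }2Q\quad\Longrightarrow\quad|\nu(g\one_Q)|\le Ca\,h(z)^2P_0(Q).
\end{equation}
Indeed, by \eqref{basic}, $M_Q$ is comparable to $nf_0(z)s^d\ge c(nf_0(z))^{1/2}\ge cn^{1/10}$. It remains to apply \eqref{noise0} to $g+a|x-z|^2/2$ and to $a|x-z|^2/2$.

\subsection{The cost of nonconvexity}
Put $S_n:=(\log n)^{-4}$. By \eqref{basic}, if $x\in A_{\log n}$ and $L$ is fixed, the oscillation of $\vp_0$ on $B(x,LS_n^{1/2})$ tends to zero as $n\to\infty$, uniformly in $x$. Thus $f_0$ and $h$ vary by at most a factor of two on such balls. This is used below without further comment.

\begin{definition}
A dyadic cube with center $z$ is \emph{$S$-regular} if its side lies in $(S^{1/2}/2,S^{1/2}]$, $z\in A_{(3/4)\log n}$, $h(z)\le S\le S_n$, and $|w|\le S$ on $B(z,5\sqrt{dS})$.
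\end{definition}

\begin{lemma}\label{lem:defect}
Suppose the sample lies in $\Omega$. Let $E$ be a union of $S$-regular cubes, and let $b\ge0$. If $G$ is continuous on $\CC$ and $D^2G\ge-b\one_EI$ in the interior of $\CC$, then
\begin{equation}
\eta(G)\ge-CbS^2P_0(E).
\end{equation}
\end{lemma}

\begin{proof}
Let $Q$ be one of the cubes, $z$ its center, and $B=B(z,5\sqrt{dS})$. Since $w$ is finite on $B$, we have $B\subset\CC$. Define
\[
\psi(x):=(d+1)S-|x-z|^2/4,\qquad q_Q:=(\psi-w)_+\one_B.
\]
We have $\psi>S$ near $\overline Q$, and $\psi<-S$ when $|x-z|^2>4(d+2)S$. Hence $q_Q$ vanishes near $\partial B$. On $B$, the function $\hp+q_Q$ is the maximum of the convex functions $\hp$ and $\vp_0+\psi$. Near $\overline Q$ it equals $\vp_0+\psi$. Therefore
\begin{equation}\label{qconv}
D^2(\hp+q_Q)\ge\tfrac12\one_QI\quad\text{in the interior of }\CC.
\end{equation}

The support of $q_Q$ meets at most $C$ dyadic cubes of the same size as $Q$, and their doubles lie in $B$. Apply \eqref{noise} with $a=C$ on these cubes, to $\max(w,\psi)$ and to $w$. This gives $|\nu(q_Q)|\le CS^2P_0(Q)$. Also, $|f_0-\hf|\le CSf_0$ and $0\le q_Q\le CS$ on $B$. Consequently, $|\eta(q_Q)|\le CS^2P_0(Q)$.

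By \eqref{qconv}, the function $G+2b\sum_Q(\hp+q_Q)$ is convex on $\CC$. Now \eqref{kkt} gives $\eta(G)\ge-2b\sum_Q\eta(q_Q)$.
\end{proof}

We will twice apply the lemma to $G=\hp-\chi w$, where $\chi\in C^2(\R^d)$ and $0\le\chi\le1$. In this case $\eta(G)=-\eta(\chi w)$ and
\begin{equation}\label{product}
\begin{split}
&D^2(\hp-\chi w)=(1-\chi)D^2\hp+\chi D^2\vp_0-\CR\ge\chi I-\CR,\\
&\CR:=\nabla\chi\otimes\nabla w+\nabla w\otimes\nabla\chi+wD^2\chi.
\end{split}
\end{equation}

\section{Proving the uniform bound on $w$}\label{sec:unif}

Throughout this section the sample lies in $\Omega$. Our goal is the following result.

\begin{lemma}\label{lem:unif}
There is a constant $K\ge1$ such that $|w(x)|\le Kh(x)$ whenever $\vp_0(x)\le\frac23\log n-1$.
\end{lemma}

\subsection{Improving a rough bound}
The first step is a Caccioppoli type estimate with an exponential weight.

\begin{lemma}\label{lem:improve}
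Let $t\le\frac23\log n$. If $|w|\le S_n$ on $A_t$, then $|w|\le Ch$ on $A_{t-1}$.
\end{lemma}

\begin{proof}
We show that there are constants $L,K_0$ with the following property. If $x\in A_t$ and $K_0h(x)\le S\le S_n$, then
\begin{equation}\label{halve}
|w|\le S\text{ on }B(x,LS^{1/2})\quad\Longrightarrow\quad|w(x)|\le S/2.
\end{equation}
Let $L\ge20\sqrt d$ and $K_0\ge2$. In the proof of \eqref{halve}, the constants $c,C$ do not depend on $L$ and $K_0$. Write $u=(y-x)/S^{1/2}$ and $p=f_0(x)S^{d/2}$. Set
\[
\chi(y)=\omega(y)\zeta(u),\qquad\omega(y)=\exp\big(-\epsilon\sqrt{1+|u|^2}\big),\qquad 0<\epsilon\le1.
\]
Here $0\le\zeta\le1$, $\zeta=1$ for $|u|\le L/4$, $\zeta=0$ for $|u|\ge L/2$, and $\|\zeta\|_{C^2}\le C$. The dyadic cubes with side in $(S^{1/2}/2,S^{1/2}]$ that meet the support of $\chi$ are $S$-regular. Their union $E$ satisfies $P_0(E)\le CL^dp$.

By \eqref{grad}, the matrix $\CR$ in \eqref{product} satisfies $|\CR|\le C\omega$ almost everywhere, and $|\CR|\le C\epsilon\chi$ where $|u|\le L/4$. Fix $\epsilon$ so that the last bound is at most $\chi$. Then $D^2(\hp-\chi w)\ge-Ce^{-\epsilon L/4}\one_EI$, and Lemma~\ref{lem:defect} gives
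\begin{equation}\label{c1}
\eta(\chi w)\le CL^de^{-\epsilon L/4}S^2p.
\end{equation}
Next, $|\chi w|\le S\omega$ and $D^2(\chi w)=\chi D^2w+\CR\ge-C\omega I$. Apply \eqref{noise} with $a=C\sup_{2Q}\omega$ to each cube $Q$ of $E$, and sum. Since $\omega$ decays exponentially,
\begin{equation}\label{c2}
|\nu(\chi w)|\le Ch(x)^2p\le CK_0^{-2}S^2p.
\end{equation}
Suppose $|w(x)|>S/2$. By \eqref{grad}, $|w|\ge S/4$ on $B(x,cS^{1/2})$. Hence
\[
\eta(\chi w)-\nu(\chi w)=\int\chi f_0(1-e^{-w})w\,dy\ge cS^2p,
\]
because the integrand is nonnegative. For large $L$ and $K_0$ this contradicts \eqref{c1} and \eqref{c2}. Thus \eqref{halve} holds.

Now let $x\in A_{t-1}$. Put $\sigma_j=2^{-j}S_n$ and $R_j=L\sum_{i\ge j}\sigma_i^{1/2}$. Then $B(x,R_0)\subset A_t$, and $h\le2h(x)$ on this ball. As long as $\sigma_j\ge2K_0h(x)$, \eqref{halve} turns the bound $|w|\le\sigma_j$ on $B(x,R_j)$ into the bound $|w|\le\sigma_{j+1}$ on $B(x,R_{j+1})$. Hence $|w(x)|\le2K_0h(x)$.
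\end{proof}

\subsection{Propagation into the tails}
A global Hellinger bound gives the hypothesis of Lemma~\ref{lem:improve} only when $t$ is a small multiple of $\log n$. We reach larger $t$ in finitely many steps. Fix a smooth function $\vartheta:\R\to[0,1]$ that equals $0$ on $(-\infty,-3]$ and $1$ on $[-2,\infty)$. Let $\chi_0\equiv1$, and $\chi_t:=\vartheta(\vp_0-t)$ for $t>0$. The next lemma is proved in Appendix~\ref{app:tail}.

\begin{lemma}\label{lem:tail}
For $0\le t\le\frac23\log n$ one has
\begin{equation}
\int\chi_t\hel dx\le\eta(\chi_tw)+e^{-t}n^{-1/(11d)}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:unif}]
Put $\theta=1/(12d)$, and consider the inequality
\begin{equation}\label{Ht}
\int\chi_t\hel dx\le e^{-t}n^{-\theta}.
\end{equation}
It holds for $t=0$ by Lemma~\ref{lem:tail}, because $\eta(w)=-\eta(\vp_0)\le0$.

Suppose \eqref{Ht} holds for some $t\le\frac23\log n$, and, if $t>0$, also $|w|\le S_n$ on $A_t$. We claim that $|w|\le S_n$ on $A_{t'}$, where $t'=t+\frac\theta2\log n$. Take $x\in A_{t'}$, with $x\notin A_t$ if $t>0$, and put $r=(\log n)^{-3}$. On $B(x,r)$ we have $\chi_t=1$ and $f_0\ge e^{-t'-1}$. Hence
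\[
\int_{B(x,r)}(1-e^{-w/2})^2dy\le Cn^{-\theta/2}.
\]
So $|w|\le r^2$ on $B(x,r)$ outside a set of volume $o(r^d)$. Outside this set, the convex function $W(y)=w(y)+\Lambda|y-x|^2/2$ satisfies $|W|\le Cr^2$. Every point of $B(x,r/2)$ is the midpoint of two nonexceptional points, so $W\le Cr^2$ on that ball. Choosing a nonexceptional $y\in B(x,r/4)$, we also get $W(x)\ge2W(y)-W(2y-x)\ge-Cr^2$. Thus $|w(x)|\le Cr^2\le S_n$, as claimed.

Conversely, suppose $\frac\theta2\log n\le t\le\frac23\log n$ and $|w|\le S_n$ on $A_t$. We claim that \eqref{Ht} holds. Let $S=n^{-1/(4d)}$. On $A_{t-1}$ we have $h\le\lambda_nn^{-1/(3d)}\le S$, and $|w|\le S$ by Lemma~\ref{lem:improve}. For $\chi=\chi_t$, the matrix $\CR$ is supported in the shell $\{t-3\le\vp_0\le t-2\}$, and $|\CR|\le\tC S^{1/2}\le1$ by \eqref{grad}. The shell is covered by $S$-regular cubes of total $P_0$-measure at most $\tC e^{-t}$. By \eqref{product} and Lemma~\ref{lem:defect}, $\eta(\chi_tw)\le\tC e^{-t}n^{-1/(2d)}$. Lemma~\ref{lem:tail} now gives \eqref{Ht}.

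Alternating the two claims, we obtain $|w|\le S_n$ on $A_{(2/3)\log n}$. One more application of Lemma~\ref{lem:improve} completes the proof.
\end{proof}

\section{Bounding the local $L^2$ error}\label{sec:local}

Fix $x_0\in A_{(3/5)\log n}$. In this section $a\lesssim b$ means $a\le C(1+|x_0|)^Cb$, and we write
\begin{equation}\label{params}
\begin{split}
&F=f_0(x_0),\quad N=nF,\quad h=h(x_0),\quad\delta=N^{-2/(d+4)},\quad r=h^{2/(\beta+2)},\\
&\rho=\rho(x_0)=\kappa/(1+|x_0|),\qquad U=B(x_0,20\rho).
\end{split}
\end{equation}
The small constant $\kappa$ is chosen below. Since $N\ge n^{2/5}$, the numbers $h,\delta,r$ are at most $n^{-c}$, whereas $1+|x_0|\le\tC$. Note also that $r\ge h^{1/2}$. We prove the following result.

\begin{lemma}\label{lem:local}
With probability at least $1-6/n$, the sample lies in $\Omega$ and
\begin{equation}
\int_{B(x_0,\rho)}w^2dx\lesssim\delta^2+h^{4\beta/(\beta+2)}.
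\end{equation}
\end{lemma}

\subsection{Local coordinates and conditioning}
Consider the triangular map
\begin{equation}
\Theta(x)=\Big(\frac1F\int_{x_{0,1}}^{x_1}f_0(s,x_2,\dots,x_d)\,ds,\ x_2-x_{0,2},\ \dots,\ x_d-x_{0,d}\Big).
\end{equation}
It is injective and $\det D\Theta=f_0/F$. So it carries $P_0$ to $F$ times Lebesgue measure on its image. By \eqref{basic}, we can fix $\kappa=\kappa(d,\Lambda)$ so that $|\vp_0-\vp_0(x_0)|\le1/2$ and $|D\Theta-I|\le1/2$ on $2U$. Then
\[
\Theta(B(x_0,\rho))\subset B(0,2\rho),\qquad\Theta(U)\supset B(0,10\rho),
\]
and $V:=\Theta^{-1}(B(0,6\rho))$ lies in $B(x_0,12\rho)$. The maps $\Theta$ on $U$ and $\Theta^{-1}$ on $B(0,10\rho)$ are as smooth as $\vp_0$, with H\"older norms $\lesssim1$. For a function $g$ on $U$, write $\tilde g=g\circ\Theta^{-1}$, and let $\|g\|$ be the norm in $L^2(U,dx)$.

Put $S=2Kh$. By Lemma~\ref{lem:unif}, on $\Omega$ we have $|w|\le S$ on $2U$. In particular, every dyadic cube with side in $(S^{1/2}/2,S^{1/2}]$ that meets $U$ is then $S$-regular. The convexity of the exponential function gives
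\begin{equation}\label{strong}
\CE\Big(\frac{v+v'}2\Big)\le\frac{\CE(v)+\CE(v')}2-cF\|v-v'\|^2\quad\text{if }|v|,|v'|\le S\text{ on }U.
\end{equation}
No convexity of $\vp_0+v$ or $\vp_0+v'$ is needed here.

Let $\CG$ consist of the set of indices $i$ with $X_i\in U$, together with the values of all the other observations. Let $m$ be the number of these indices. Given $\CG$, the $m$ observations in $U$ are independent, with law $P_0(\,\cdot\,|U)$. Call a value of $\CG$ \emph{typical} if
\[
\PP(\Omega^c\,|\,\CG)\le1/n\quad\text{and}\quad m\le2nP_0(U).
\]
By the Markov and Bernstein inequalities, $\CG$ is typical with probability at least $1-4/n$. For the rest of the section we fix a typical value. The next lemma is proved in Appendix~\ref{app:stab}.

\begin{lemma}\label{lem:stab}
There are a continuous function $g_*$ on $U$ and a number $z_*$, both depending only on the value of $\CG$, with the following property. With conditional probability at least $1-2/n$, the sample lies in $\Omega$ and
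\begin{equation}\label{stab}
\|w-g_*\|\le C\delta,\qquad|\CE(w)-z_*|\le F\delta^2.
\end{equation}
\end{lemma}

\subsection{Moving the sample}

\begin{lemma}\label{lem:flow}
For every vector $y_0$ with $|y_0|\le r$ one has
\begin{equation}\label{modulus}
\int_{B(0,3\rho)}|\tilde g_*(y+y_0)-\tilde g_*(y)|^2dy\lesssim\delta^2+h^2r^\alpha.
\end{equation}
\end{lemma}

\begin{proof}
Write $y_0=2ae$, where $|e|=1$ and $0\le a\le r/2$. Let $\zeta$ be a smooth cutoff at the scale $\rho$, equal to $1$ on $B(0,5\rho)$ and supported in $B(0,6\rho)$. The vector field
\[
Y_i(y)=\frac1{d-1}\sum_j\partial_j\big[\zeta(y)(e_iy_j-e_jy_i)\big]
\]
is divergence free and equals $e$ on $B(0,5\rho)$. Let $T_s$ be its flow. Then $T_s(y)=y+se$ for $y\in B(0,4\rho)$ and $|s|\le r$. Define $\Phi_s=\Theta^{-1}\circ T_s\circ\Theta$ on $V$, and let $\Phi_s$ be the identity elsewhere. This is a $C^2$ diffeomorphism of $\R^d$ that preserves $P_0$, $U$ and $V$.

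Set $H_s=D\Phi_s^T\,(D^2\vp_0\circ\Phi_s)\,D\Phi_s$, so that $H_0=D^2\vp_0$. We have
\begin{equation}\label{second}
|H_a+H_{-a}-2H_0|\lesssim r^\alpha,\qquad|D^2\Phi_{\pm a}|\lesssim r^{\min(\alpha,1)}.
\end{equation}
To see this, note that the derivatives of $T_s(y)$ in $(s,y)$ up to order four are $\lesssim1$ for $|s|\le r$. By the chain rule and Assumption~\ref{ass}, the function $s\mapsto H_s(x)$ is $\alpha$-H\"older if $\alpha\le1$, and has an $(\alpha-1)$-H\"older derivative if $\alpha>1$, with constant $\lesssim1$. This gives the first bound. Similarly, $s\mapsto D^2\Phi_s(x)$ is $\min(\alpha,1)$-H\"older and vanishes at $s=0$. This gives the second.

Consider the samples $X_i^\pm=\Phi_{\pm a}(X_i)$, $1\le i\le n$. Each of them has the same value of $\CG$ and the same conditional law as the original sample. So, with conditional probability at least $1-6/n>0$, the conclusion of Lemma~\ref{lem:stab} holds for all three samples, with the same $g_*$ and $z_*$. Since \eqref{modulus} is a deterministic statement, we may fix one such realization.

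Let $w^\pm$ and $\CE^\pm$ be the analogues of $w$ and $\CE$ for the two new samples. Set
\[
v^\pm=w^\pm\circ\Phi_{\pm a},\qquad v=(v^++v^-)/2.
\]
Since $\Phi_{\pm a}$ preserves $P_0$, we have the identity $\CE(v^\pm)=\CE^\pm(w^\pm)$. Therefore, by \eqref{stab} and \eqref{strong},
\begin{equation}\label{upper}
\CE(v)\le\CE(w)+2F\delta^2-cF\|v^+-v^-\|^2.
\end{equation}

Next we bound $\CE(v)$ from below. The convex hull of each of the three samples contains $U$, and the samples agree outside $U$. Hence the three hulls coincide. So $v$ is continuous on $\CC$ and equals $+\infty$ outside $\CC$. We have $D^2w^\pm\ge-D^2\vp_0$. On $U$ we also have $|\nabla w^\pm|\le Ch^{1/2}$, by \eqref{grad}. The chain rule, applied to mollifications of $w^\pm$, gives in the limit
\[
D^2v^\pm\ge-H_{\pm a}-Ch^{1/2}|D^2\Phi_{\pm a}|\,I.
\]
Outside $V$, $H_{\pm a}=H_0$ and $D^2\Phi_{\pm a}=0$. Average the two inequalities, and use \eqref{second} and $h^{1/2}\le r$. This yields
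\[
D^2(\vp_0+v)\ge-b\one_VI,\qquad b\lesssim r^\alpha.
\]
By the convexity of the exponential function, \eqref{kkt}, and Lemma~\ref{lem:defect},
\[
\CE(v)-\CE(w)\ge\eta(v-w)=\eta(\vp_0+v)\ge-CbS^2F.
\]
Together with \eqref{upper}, this gives $\|v^+-v^-\|^2\lesssim\delta^2+h^2r^\alpha$.

Finally, $\|v^\pm-g_*\circ\Phi_{\pm a}\|\le C\delta$ by \eqref{stab}. Passing to the coordinates $y=\Theta(x)$, we obtain
\[
\int_{B(0,4\rho)}|\tilde g_*(y+ae)-\tilde g_*(y-ae)|^2dy\lesssim\delta^2+h^2r^\alpha,
\]
which implies \eqref{modulus}.
\end{proof}

\subsection{Local averages. End of proof of Lemma~\ref{lem:local}}
Fix a smooth even probability density $k$ supported in the unit ball, and put $k_r(y)=r^{-d}k(y/r)$. We claim that, on $\Omega$,
\begin{equation}\label{weak}
|(\tilde w*k_r)(y)|\lesssim h^2/r^2,\qquad y\in B(0,2\rho).
\end{equation}
Let $G(x)=k_r(\Theta(x)-y)$. This function is supported in a ball of radius $2r$ contained in $U$. It satisfies $|G|\lesssim r^{-d}$, $|D^2G|\lesssim r^{-d-2}$ and $P_0(G)=F$. Since $S^{1/2}\le Cr$, its support is covered by $S$-regular cubes of total $P_0$-measure at most $CFr^d$. Lemma~\ref{lem:defect}, applied to $G$ and to $-G$, gives $|\eta(G)|\lesssim Fh^2/r^2$. Estimate \eqref{noise}, applied on cubes with side in $[r,2r)$, gives $|\nu(G)|\lesssim Fh^2/r^2$. Moreover,
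\[
\eta(G)-\nu(G)=\int f_0(1-e^{-w})G\,dx=F\,(\tilde w*k_r)(y)+O(FS^2).
\]
This proves \eqref{weak}.

Suppose the conclusion of Lemma~\ref{lem:stab} holds. On $B(0,2\rho)$ write
\[
\tilde w=\tilde w*k_r+(\tilde g_*-\tilde g_**k_r)+(\tilde w-\tilde g_*)-(\tilde w-\tilde g_*)*k_r.
\]
We bound the first term by \eqref{weak}, the second by Lemma~\ref{lem:flow} and Jensen's inequality, and the last two by \eqref{stab}. This gives
\[
\int_{B(x_0,\rho)}w^2dx\lesssim h^4/r^4+h^2r^\alpha+\delta^2.
\]
By \eqref{params}, each of the first two terms equals $h^{4\beta/(\beta+2)}$. The last inequality involves neither $g_*$ nor $z_*$. It holds on a subset of $\Omega$ of conditional probability at least $1-2/n$, for every typical value of $\CG$. Integration over $\CG$ proves Lemma~\ref{lem:local}.

\section{Summing the local bounds. End of proof of Theorem~\ref{thm:main}}\label{sec:sum}

Since $d_H^2\le2$, we may assume that $n$ is large. Define
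\[
J(x_0):=\int_{B(x_0,\rho(x_0))}\hel dx\le2,\qquad x_0\in A_{(3/5)\log n}.
\]
On $\Omega$, the integrand is at most $Cf_0(x_0)w^2$. By Lemma~\ref{lem:local} and \eqref{h},
\begin{equation}\label{EJ}
\E J(x_0)\le C(1+|x_0|)^Cf_0(x_0)\Big[(nf_0(x_0))^{-\frac4{d+4}}+\lambda_n^4(nf_0(x_0))^{-\gamma}\Big]+\frac{12}n.
\end{equation}
Put $T=\frac35\log n-1$. If $x\in A_T$ and $x_0\in B(x,\rho(x)/2)$, then $x_0\in A_{T+1}$ and $x\in B(x_0,\rho(x_0))$. Hence, by Fubini's theorem,
\[
\int_{A_T}\hel dx\le C\int_{A_{T+1}}\rho(x_0)^{-d}J(x_0)\,dx_0.
\]
Both $4/(d+4)$ and $\gamma$ are at most $2/3$, and $\int(1+|x|)^Cf_0^{1/3}dx$ is bounded by a constant. So \eqref{EJ} implies
\begin{equation}\label{bulk}
\E\int_{A_T}\hel dx\le C\big(n^{-4/(d+4)}+\lambda_n^4n^{-\gamma}\big)+\tC/n.
\end{equation}
If $d\ge5$, then $\lambda_n=1$. If $d=4$, then $\gamma>1/2$, and the term with $\lambda_n$ is absorbed by the first one.

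It remains to treat the complement of $A_T$. The function $g=(\vp_0-T+1)_+$ is convex, and $g\ge1$ outside $A_T$. By \eqref{kkt}, $\hat P(g)\le P_n(g)$. Hence, by \eqref{basic},
\[
\E\int_{A_T^c}\hel dx\le P_0(g)+\E\hat P(g)\le2P_0(g)\le\tC n^{-3/5}.
\]
Since $3/5>4/(d+4)$, this and \eqref{bulk} prove \eqref{main}. The last assertion of the theorem holds because $\gamma\ge4/(d+4)$ exactly when $\beta\ge d/2$.

\section{Lower bounds. Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We perturb $\vp_0$ at the scale of the sample spacing, in the spirit of \cite{BM}. Let $s=n^{-1/d}$, and pick at least $cn$ disjoint cubes $Q\subset[0,1]^d$ of side $s$, with centers $z_Q$. Fix a nonzero $\psi\in C_0^\infty((-1/2,1/2)^d)$ with $0\le\psi\le1$ and $D^2\psi\ge-I$. Define
\[
G(x)=s^2\sum_{Q:\,P_n(Q)=0}\psi\big((x-z_Q)/s\big).
\]
Then $\vp_0+G$ is convex and $P_n(G)=0$. By \eqref{kkt},
\[
\eta(\vp_0)\ge\hat P(G)\ge P_0(G)-s^2\int|\hf-f_0|\,dx\ge P_0(G)-2s^2d_H.
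\]
Each cube is empty with probability at least $c$, so $\E P_0(G)\ge cs^2$. By Theorem~\ref{thm:main}, $\E d_H\to0$. Hence, for large $n$,
\begin{equation}\label{shrink}
\E\eta(\vp_0)\ge cn^{-2/d}.
\end{equation}
Since $\eta(\hp)=0$, we have $d_X^2=\eta(\vp_0)+\int\hf\log(\hf/f_0)\,dx\ge\eta(\vp_0)$. This proves the first bound.

For the second, put $\vp=\vp_0-\vp_0(0)\ge0$. The function $\vp^2$ is convex, so $\E\hat P(\vp^2)\le P_0(\vp^2)\le C$. Using $\E\nu(\vp)=0$ and the Cauchy--Schwarz inequality, we find
\[
\E\eta(\vp_0)=\E\int(f_0-\hf)\vp\,dx\le\big(\E d_H^2\big)^{1/2}\big(2P_0(\vp^2)+2\E\hat P(\vp^2)\big)^{1/2}.
\]
Together with \eqref{shrink}, this gives $\E d_H^2\ge cn^{-4/d}$.

\appendix

\section{Proof of Lemma~\ref{lem:event}}\label{app:event}

By \eqref{basic} and a union bound, the first inequality in \eqref{tails} fails with probability at most $\tC n^{-3}$. The expected number of observations with $\vp_0>\frac56\log n$ is at most $\tC n^{1/6}$. By Bernstein's inequality, the second inequality in \eqref{tails} fails with probability at most $n^{-2}$.

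Fix a cube $Q$ as in the lemma, and write $M=M_Q$. Let $Z$ be the supremum of $n|\nu(g\one_Q)|$ over the convex functions $g:2Q\to[-1,1]$. Let $m_Q$ be the number of observations in $Q$. Symmetrization, Dudley's bound applied conditionally on the sample, and \eqref{bron} give, for any $u\in(0,1)$,
\[
\E Z\le C\,\E\Big[um_Q+m_Q^{1/2}\int_u^1v^{-d/4}dv\Big]\le C\Big[uM+M^{1/2}\int_u^1v^{-d/4}dv\Big].
\]
With $u=M^{-2/d}$ we get $\E Z\le C\lambda_n^2M^{1-2/d}$. Since $M\ge n^{1/20}$, also
\[
\sqrt{M\log n}+\log n\le C\lambda_n^2M^{1-2/d}.
\]
Talagrand's inequality with $\tau=4\log n$ shows that \eqref{noise0} holds for this cube with probability at least $1-n^{-4}$. The cubes under consideration have at most $C\log n$ different sizes, and there are at most $n$ cubes of each size. A union bound finishes the proof.

\section{Proof of Lemma~\ref{lem:tail}}\label{app:tail}

The argument is a weighted version of the reduction to convex level sets used in \cite{SD,CDSS,KDR}. Write $\chi=\chi_t$.

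\subsection{Discrepancy over convex sets}
We first show that
\begin{equation}\label{disc}
|\nu(\chi\one_D)|\le\tC e^{-t}n^{-1/(10d)}\quad\text{for every convex set }D.
\end{equation}
Let $s$ be a power of two comparable to $n^{-1/(10d)}$. Consider the dyadic cubes of side $s$ that meet both $A_{(5/6)\log n}$ and the support of $\chi$. Each of them has $M_Q\ge cn^{1/15}$ and $P_0(Q)\le Ce^{-t}s^d$. By \eqref{noise0} with $g=1$, $|\nu(Q)|\le sP_0(Q)$. The oscillation of $\chi$ on $Q$ is at most $\tC s$.

These cubes lie in a ball of radius $\tC$, so there are at most $\tC s^{-d}$ of them. At most $\tC s^{1-d}$ of them meet both $D$ and its complement, since they lie near the boundary of a convex set. A cube contained in $D$ contributes at most $\tC sP_0(Q)$ to the left side of \eqref{disc}. A boundary cube contributes at most $3P_0(Q)$. The total is at most $\tC e^{-t}s$. By \eqref{basic} and \eqref{tails}, the rest of $\R^d$ contributes at most $2n^{-4/5}\le2e^{-t}n^{-2/15}$. This proves \eqref{disc}.

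\subsection{A lower bound on $\hp$}
Let $\min\hp=-\mu$, and suppose $\mu\ge\log n$. The set $\{\hp\le1-\mu\}$ has volume at most $e^{1-\mu}$. By convexity, $D=\{\hp\le\mu\}$ lies in the dilate of this set by the factor $2\mu$ about a minimizer. So $D$ has volume at most $(2\mu)^de^{1-\mu}$. By \eqref{disc} with $t=0$, $P_n(D)\le1/4$, and hence $P_n(\hp)\ge\mu/2$. On the other hand, $P_n(\hp)\le P_n(\vp_0)\le4\log n$. Therefore, in all cases, $\hp\ge-8\log n$.

\subsection{Truncation}
Put $\ell=4\log n$. If $g\ge-2\ell$ is convex, then
\[
\min(g,\ell)=\ell-\int_{-2\ell}^\ell\one_{\{g\le u\}}du.
\]
So $|\nu(\chi\min(g,\ell))|$ obeys the bound in \eqref{disc}. Apply this to $g=\hp$ and to $g=\vp_0$, and recall that $\vp_0\le\ell$ at the observations. We get
\[
\begin{split}
P_n(\chi w)&\ge P_n\big(\chi[\min(\hp,\ell)-\min(\vp_0,\ell)]\big)\\
&\ge P_0\big(\chi[\min(\hp,\ell)-\vp_0]\big)-\tC e^{-t}n^{-1/(10d)}.
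\end{split}
\]
Consequently,
\begin{equation}\label{Psi}
\eta(\chi w)\ge\int\chi\Psi\,dx-\tC e^{-t}n^{-1/(10d)},\quad\Psi:=f_0[\min(\hp,\ell)-\vp_0]-\hf w,
\end{equation}
where $\hf w=0$ outside $\CC$. Where $\hp\le\ell$, we have
\[
\Psi=(f_0-\hf)\log(f_0/\hf)\ge\hel.
\]
Where $\hp>\ell$, we use $\hel\le f_0+\hf$ and obtain
\[
\Psi-\hel\ge f_0(\ell-1-\vp_0)-\hf(1+w)\ge-f_0(\vp_0+1-\ell)_+-C\ell e^{-\ell}\one_\CC.
\]
By \eqref{basic} and $\CC\subset A_\ell$, the integral of the last expression is at least $-\tC n^{-4}$. Inserting these bounds into \eqref{Psi} proves the lemma.

\section{Proof of Lemma~\ref{lem:stab}}\label{app:stab}

All probabilities and expectations in this appendix are conditional on the fixed typical value of $\CG$. We will use that $m\le2nP_0(U)\le CN$ and $N\delta^2=\delta^{-d/2}\ge n^c$.

Let $\CK$ be the set of all $v$ such that $\vp_0+v:\R^d\to(-\infty,\infty]$ is convex, $|v|\le S$ on $2U$, and $\CE(v)<\infty$. This set is convex, contains $0$, and does not depend on the observations in $U$. On $\Omega$ it contains $w$. By \eqref{grad}, its members are uniformly Lipschitz on $U$. So the infima defined below are continuous functions of the observations in $U$.

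\subsection{The optimal value}
Let $Z_0=\inf_\CK\CE$. On $\Omega$, $Z_0=\CE(w)$. Moving one observation within $U$ changes $Z_0$ by at most $2S/n$. In particular, $Z_0$ is bounded. Put $z_*=\E Z_0$. By McDiarmid's inequality,
\begin{equation}\label{value}
\PP(|Z_0-z_*|>F\delta^2)\le2\exp(-cN\delta^4/S^2)\le2\exp(-n^c),
\end{equation}
because $N\delta^4\ge1$ for $d\ge4$.

\subsection{The minimizer}
For $g\in\CK$ define
\[
\begin{split}
&Z(g)=\inf\{\CE(v):\ v\in\CK,\ |v-g|\le\delta\text{ on }U\},\qquad z(g)=\E Z(g),\\
&\xi(g)=P_n(g\one_U)-\E P_n(g\one_U).
\end{split}
\]
Since $z(g)\ge z_*$, we can choose $g_*\in\CK$ with $z(g_*)\le\inf_\CK z+F\delta^2$. If $v$ and $v'$ are admissible for $Z(g)$ and $Z(g_*)$, their average is admissible for $Z((g+g_*)/2)$. By \eqref{strong},
\[
Z\Big(\frac{g+g_*}2\Big)\le\frac{Z(g)+Z(g_*)}2-cF\|g-g_*\|^2+CF\delta^2.
\]
Taking expectations and using the choice of $g_*$, we get
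\begin{equation}\label{growth}
z(g)-z(g_*)\ge cF\|g-g_*\|^2-CF\delta^2,\qquad g\in\CK.
\end{equation}

The functions $g+\Lambda|x-x_0|^2/2$, $g\in\CK$, are convex and bounded by $C$ on $2U$. By \eqref{bron}, $\CK$ contains a $\delta$-net $\mathcal N$, for the uniform norm on $U$, with at most $\exp(CN\delta^2)$ elements. We include $g_*$ in $\mathcal N$.

Moving one observation within $U$ changes $Z(g)-\xi(g)$ by at most $2\delta/n$. For $\tau\ge1$, McDiarmid's inequality gives
\[
\PP\big(|Z(g)-z(g)-\xi(g)|>\tau F\delta^2\big)\le2\exp(-c\tau^2N\delta^2).
\]
The variable $n(\xi(g)-\xi(g_*))$ is a sum of independent centered terms bounded by $4S\le1$. Its variance is at most $CN\|g-g_*\|^2$. By Bernstein's inequality,
\[
\PP\big(|\xi(g)-\xi(g_*)|>\tau F\delta(\|g-g_*\|+\delta)\big)\le2\exp(-c\tau N\delta^2).
\]
Take $\tau$ to be a large constant. By a union bound, with probability at least $1-2/n$ the sample lies in $\Omega$, the event in \eqref{value} does not occur, and neither of the last two events occurs for any $g\in\mathcal N$.

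For such a sample, the second bound in \eqref{stab} holds. Pick $g\in\mathcal N$ with $|w-g|\le\delta$ on $U$. Then $Z(g)=\CE(w)\le Z(g_*)$. Hence, by \eqref{growth},
\[
0\ge Z(g)-Z(g_*)\ge cF\|g-g_*\|^2-CF\delta\|g-g_*\|-CF\delta^2.
\]
It follows that $\|g-g_*\|\le C\delta$. Therefore $\|w-g_*\|\le C\delta$, which is the first bound in \eqref{stab}.

\end{document}
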